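\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,mathtools,mathrsfs,hyperref}
\calclayout
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bS}{\mathbf S}
\newcommand{\bN}{\mathbf N}
\newcommand{\bM}{\mathbf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}

\begin{document}
\title[Square-root equations on metric measure spaces]{Nonexistence of strong solutions and local constructions for square-root stochastic equations on metric measure spaces}
\author{Claude}
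\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the stochastic Fisher--KPP equation
\[
\partial_tu=\mathcal Lu+\theta u(1-u)+\sqrt{\kappa u(1-u)}\,\dot W
\]
and other equations with square-root noise, where $\mathcal L$ generates a diffusion with sub-Gaussian heat kernel estimates on a compact metric measure space of spectral dimension less than two. Examples are metric graphs and the Sierpi\'nski gasket and carpet. We prove that on every such space the Fisher--KPP equation has no strong solution unless it starts at $0$ or $1$. Two solutions with the same initial value and the same noise can end in extinction and in fixation, respectively, so the comparison principle fails. The obstruction does not depend on how the noise enters: the process has no spatially local construction from any Gaussian or Poisson space-time noise. The same is true of super-Brownian motion in every dimension.
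\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
The subject of this paper is the equation
\begin{equation}\label{eq:spde}
\partial_tu=\mathcal Lu+b(u)+\sigma(u)\dot W,\qquad u_0=f,
\end{equation}
on a metric measure space $(\X,d,m)$. Here $\mathcal L$ generates a diffusion with semigroup $P_t$ and heat kernel $G_t$, $\dot W$ is space-time white noise, and $\sigma$ behaves like a square root at zero. A \textbf{solution} is a continuous adapted field, on some filtered space carrying $W$, such that
\[
u_t(x)=P_tf(x)+\int_0^tP_{t-s}b(u_s)(x)\,\dd s+\iint_0^tG_{t-s}(x,y)\sigma(u_s(y))W(\dd s,\dd y).
\]
It is \textbf{strong} if it is a function of $W$. The \textbf{comparison principle} asserts that solutions with the same noise and ordered initial values stay ordered. It implies pathwise uniqueness.

The two main examples are the density of super-Brownian motion, for which $b=0$ and $\sigma(u)=\sqrt u$, and the stochastic Fisher--KPP equation
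\begin{equation}\label{eq:fkpp}
\partial_tu=\mathcal Lu+\theta u(1-u)+\sqrt{\kappa u(1-u)}\,\dot W,\qquad \theta\in\R,\ \kappa>0.
\end{equation}
The latter is a scaling limit of particle systems on metric graphs \cite{Fan}. Fan, Sun and Yang \cite{FSY} proved strong well-posedness and comparison principles on general metric measure spaces for Lipschitz coefficients. Their theory leaves out both examples.

When $\X$ is a lattice, square-root coefficients cause no trouble and strong solutions exist \cite{SS}. On the real line, pathwise uniqueness holds if $\sigma$ is H\"older of order $\gamma>3/4$ \cite{MP} or $\gamma=3/4$ \cite{LXY}. For $\sigma(u)=|u|^\gamma$ it fails among signed solutions if $\gamma<3/4$ \cite{MMP14}, and among nonnegative solutions with immigration if $\gamma\le1/2$ \cite{BMP,Chen}. The case of super-Brownian motion was open for a long time. Li and Sun \cite{LS} recently showed that pathwise uniqueness fails for a tent-shaped initial value. The preprint \cite{NN} rules out strong solutions for $\sigma(u)=u^\gamma$ and all nonzero initial values, for $\gamma$ up to some exponent above $1/2$. It also reduces pathwise uniqueness to the measurability of a single vanishing event. For stable branching the answer depends on the index \cite{JYZZ}. These works concern the Laplacian on $\R$, and \cite{LS,JYZZ} rely on the spectrum of a killed Ornstein--Uhlenbeck operator.

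Our first aim is to decide whether another geometry can restore strong solutions. We show that no compact space with sub-Gaussian heat kernel estimates does.

Our second aim is to decide whether the failure belongs to the equation or to the process. Finite-range particle systems, such as the biased voter model, are built from Poisson clocks attached to the sites \cite{Har}. One might hope for a similar construction in the continuum, perhaps with infinitely many noises at each point. Xiong \cite{Xio} and Dawson and Li \cite{DL} do construct measure-valued processes as strong solutions, but their noise is indexed by cumulative mass. The noise felt by a part of the population then depends on how much mass lies far away. We show that some nonlocality is unavoidable, in every dimension. We know of no earlier result of this kind.

The proof uses \emph{islands}, which are pieces of population of mass about $r$, living for a time about $r$, and surrounded by empty space. Let $K$ be large. An island of mass $r$ produces on average at least $K^{1+\delta}$ islands of mass $r/K$. Changing the fate of one of these changes the fate of the whole with probability at least of order $1/(K\log K)$. The product of the two numbers is large, so the procedure can be iterated down to arbitrarily small scales. We obtain two almost equal noises that give different outcomes, and whose laws have uniformly square integrable densities. A measurable function of the noise cannot behave in this way.

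Several ideas come from earlier work. Li and Sun \cite{LS} perturb the solution where its density is low. The comparison of two killing rates in Section~\ref{sec:islands} parallels the eigenvalue bounds of Mueller, Mytnik and Perkins \cite{MMP17}, although we use no spectral theory. The link between pivotal regions and sensitivity to noise goes back to \cite{BKS}, and our second moment recursion resembles the one for multiplicative cascades \cite{KP}. For flows of points that are not functions of a classical noise, see \cite{LR,Tsi}.

The setting and the results occupy the rest of this section. Section~\ref{sec:prelim} gathers auxiliary lemmas, which are proved in the Appendix. We count islands in Section~\ref{sec:islands}, carry out the iteration in Section~\ref{sec:switch}, and prove the main results in Section~\ref{sec:main}.

\subsection{Model setups}

\subsubsection*{Notations}
We write $B(x,a)$ and $\bar B(x,a)$ for open and closed balls. A function $f$ is identified with the measure $f\,\dd m$. For a finite measure $f$ we write $\langle f,\phi\rangle=\int\phi\,\dd f$ and $|f|=\langle f,1\rangle$. The letters $c,C$ denote positive constants that may change from line to line.

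\subsubsection*{The space and the generator}
Let $(\X,d)$ be a connected metric space with more than one point and with compact closed balls. Let $(\xi,\Pi_x)$ be a conservative diffusion on $\X$ with generator $\mathcal L$ and a continuous symmetric transition density $G$ with respect to a Radon measure $m$. Fix $d_h,d_w$ with $2\le d_w\le d_h+1$, and put
\[
\alpha=d_h/d_w,\qquad \ell(t)=t^{1/d_w}.
\]
The spectral dimension is $2\alpha$, and our constraints give $\alpha\ge1/2$. Whenever $a$ and $\ell(t)$ are at most $\operatorname{diam}\X$, we assume
\begin{equation}\label{eq:hk}
m(B(x,a))\asymp a^{d_h},\qquad
G_t(x,y)\asymp t^{-\alpha}\exp\Big(-c\big(d(x,y)/\ell(t)\big)^{\frac{d_w}{d_w-1}}\Big),
\end{equation}
where $c$ may differ in the upper and lower bounds. On geodesic spaces the constraints on $d_w$ follow from \eqref{eq:hk} \cite{GHL}. If $T_a$ is the exit time of $\xi$ from $B(\xi_0,a)$, a standard consequence of \eqref{eq:hk} is
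\begin{equation}\label{eq:exit}
\Pi_x(T_a\le t)\le Ce^{-8a/\ell(t)};
\end{equation}
see \cite[Section 3]{Bar}.

\subsubsection*{The processes}
We treat two cases together.
\begin{itemize}
\item[(I)] $\X$ is compact, $\alpha<1$, and $u$ solves \eqref{eq:spde} with state space $E=C(\X,I)$. Here $I$ is $[0,\infty)$ or a compact interval with left endpoint $0$. The functions $b,\sigma$ are continuous on $I$, vanish at its finite endpoints, and satisfy
\[
|b(u)|+\sigma(u)^2\le Cu,\qquad \lim_{u\downarrow0}\sigma(u)^2/u=\kappa>0.
\]
\item[(II)] $\X$ and $\alpha$ are unrestricted, $E$ is the space of finite measures, and $u$ is \textbf{super-Brownian motion}. This is the continuous $E$-valued Markov process with $\E_fe^{-\langle u_t,\phi\rangle}=e^{-\langle f,V_t\phi\rangle}$ for bounded $\phi\ge0$, where
\begin{equation}\label{eq:loglap}
V_t\phi=P_t\phi-\frac12\int_0^tP_{t-s}\big[(V_s\phi)^2\big]\dd s.
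\end{equation}
\end{itemize}
In both cases $0$ is absorbing. The \textbf{extinction time} is $\zeta=\inf\{t:u_t=0\}$.

\subsubsection*{Noises}
Let $(\Theta,\pi)$ be a $\sigma$-finite standard Borel space of marks, divided into two parts. A \textbf{noise} $W$ is a random measure on $\R_+\times\X\times\Theta$ with intensity $\dd t\otimes m\otimes\pi$. It is Gaussian white noise on the first part and an independent compensated Poisson measure on the second. We identify it with the L\'evy processes $W_t(e)$, $e\in L^2(m\otimes\pi)$, which satisfy $\E W_t(e)^2=t\|e\|_2^2$. Its restriction to $B\subset\X$ is written $\one_BW$.

\subsubsection*{Local noise models}
Fix a type of noise and one of the cases (I), (II). A \textbf{local noise model} is a Borel family $(\bP_f)_{f\in E}$ of laws of pairs $(u,W)$ with three properties.
\begin{itemize}
\item[(M1)] Under $\bP_f$, $W$ is a noise of the given type, and $u$ has the law of a process as in (I) or (II) started at $f$. In case (I), $W$ need not be the noise in \eqref{eq:spde}.
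\item[(M2)] Given the history $\mathscr F_s$ of $(u,W)$, the pair $(u_{s+\cdot},W_{s+\cdot}-W_s)$ has law $\bP_{u_s}$.
\item[(M3)] Let $B$ be an open ball and let $f_1,f_2\in E$ satisfy $f_1(B^c)=f_2(B)=0$. Then one can couple $(u,W)\sim\bP_{f_1+f_2}$ with independent pairs $(u^i,W^i)\sim\bP_{f_i}$ so that
\[
u=u^1+u^2,\qquad W=\one_BW^1+\one_{B^c}W^2
\]
up to the time $S=\inf\{t:u^1_t(B^c)+u^2_t(B)>0\}$.
\end{itemize}
Property (M3) says that separated populations each use the noise in their own region. The model is a \textbf{local construction} if $u$ is a function of $W$ under every $\bP_f$.

\subsection{Main results}

\begin{thm}\label{thm:local}
Let $(\bP_f)$ be a local noise model in case \textup{(I)} or \textup{(II)}, and let $f\ne0$.
\begin{enumerate}
\item If $\bP_f(\zeta<T)>0$, then $\zeta\wedge T$ is not $\bP_f$-almost surely equal to a function of $W$.
\item Suppose that $\bP_f(\zeta<\infty)>0$ and that $\inf_{|g|\ge a}\bP_g(\zeta=\infty)>0$ for all small $a>0$. Then the same is true of $\one_{\{\zeta=\infty\}}$.
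\end{enumerate}
In particular, no local construction exists.
\end{thm}

\begin{thm}\label{thm:spde}
In case \textup{(I)}, pathwise uniqueness and the comparison principle fail for $I$-valued solutions of \eqref{eq:spde}. If uniqueness in law holds for all initial values, then there is no strong solution on $[0,T]$ from any $f\ne0$ for which $\zeta<T$ has positive probability.
\end{thm}

\begin{corollary}\label{cor:fkpp}
Let $\X$ be compact, let $\alpha<1$, and let $f\in C(\X,[0,1])$ differ from the constants $0$ and $1$. Then \eqref{eq:fkpp} has no strong solution. It has two solutions $u,u'$ with initial value $f$ and the same noise such that
\[
\mathbb P\big(u_t\equiv0\text{ and }u'_t\equiv1\text{ for all large }t\big)>0.
\]
\end{corollary}

\subsection{Examples}

\begin{example}
Case (I) includes compact connected metric graphs, where $d_h=1$ and $d_w=2$. It also includes the Sierpi\'nski gasket, where $\alpha=\log3/\log5$, and the planar Sierpi\'nski carpet \cite{Bar,BB}. On these spaces the equation $\partial_tu=\mathcal Lu+\sqrt u\,\dot W$ is unique in law by \eqref{eq:loglap}, and $\mathbb P(\zeta\le t)=e^{-2|f|/t}$. So it has no strong solution on any time interval, from any $f\ne0$.
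\end{example}

\begin{example}
Case (II) includes $\R^n$ for every $n\ge1$, compact connected Riemannian manifolds, and unbounded gaskets and carpets. For $n\ge2$ the process has no density, but Theorem~\ref{thm:local} still applies.
\end{example}

\section{Preliminaries}\label{sec:prelim}

Fix a local noise model. In case (I) we divide $u$ by $\kappa$, so that $\kappa=1$. Bounds on $\|u_t\|_\infty$ are needed only in case (I), and in case (II) they are to be omitted.

We write $X$ for super-Brownian motion and $\bS_f$ for its law and expectation. The following facts are standard; see \cite[Chapters 2, 5 and 8]{Li}. At positive times $X$ is the sum of a Poisson process of \textbf{clusters} with intensity $\int f(\dd z)\bN_z$, and
\begin{equation}\label{eq:mass}
\bN_z(|X_t|>a)=\frac2te^{-2a/t},\qquad a\ge0.
\end{equation}
The Feynman--Kac formula, applied to \eqref{eq:loglap} and to its derivative in a bounded direction $\varphi\ge0$, gives
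\begin{align}
V_t\phi(z)&=\Pi_z\Big[\phi(\xi_t)e^{-\frac12\int_0^tV_{t-s}\phi(\xi_s)\dd s}\Big],\label{eq:fk}\\
\bS_f\big[\langle X_t,\varphi\rangle e^{-\langle X_t,\phi\rangle}\big]
&=e^{-\langle f,V_t\phi\rangle}\int f(\dd z)\,\Pi_z\Big[\varphi(\xi_t)e^{-\int_0^tV_{t-s}\phi(\xi_s)\dd s}\Big].\label{eq:palm}
\end{align}

Call a functional $F$ of the path \textbf{linear} if it is an increasing limit of finite sums $\sum_k\langle X_{t_k},\phi_k\rangle$ with $t_k>0$ and $\phi_k\ge0$ bounded. For a time interval $J$ and an open set $O$, let $F_{J,O}$ equal $\infty$ if the path charges $O$ during $J$, and $0$ otherwise. This functional is linear. If $F$ depends only on times after $s$, let $V^F(s,z)$ be the integral of $1-e^{-F}$ against the measure of clusters born at $z$ at time $s$. Then $\bS_fe^{-F}=e^{-\langle f,V^F(0)\rangle}$, and $V^F$ is increasing and subadditive in $F$.

The first lemma shows that clusters do not travel far.

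\begin{lemma}\label{lem:hit}
If $O$ is open and $a=d(z,O)>0$, then for all $T>0$,
\[
\bN_z\big(X\text{ charges }O\text{ during }(0,T]\big)\le Ca^{-d_w}e^{-4a/\ell(T)}.
\]
\end{lemma}

Call a cluster born at $z$ \textbf{$s$-regular} if it stays in $\bar B(z,(R_0-1)\ell(s))$ and its mass at age $s$ lies in $[s,2s]$. By \eqref{eq:mass} and Lemma~\ref{lem:hit}, we can fix $R_0$ so that
\begin{equation}\label{eq:regular}
\bN_z(s\text{-regular})\ge c/s.
\end{equation}

The next lemma transfers estimates from $X$ to small solutions of \eqref{eq:spde}. In case (II) there is nothing to transfer.

\begin{lemma}\label{lem:transfer}
In case \textup{(I)} there is $\eta\in(0,(1-\alpha)/2]$ such that the following hold as $r\downarrow0$, uniformly over all solutions.
\begin{enumerate}
\item If $\|f\|_\infty\le1$, then $\sup_{t\le4r}\|u_t-P_tf\|_\infty\le r^{2\eta}$ with probability $1-o(1)$.
\item Fix a closed set $U_0$ and an open set $U_1$ with $U_0\subset U_1\subset[0,\infty]^k$. Uniformly in $\|f\|_\infty\le3r^\eta$ and in linear functionals $F_1,\dots,F_k$ of the path on $[0,4r]$,
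\[
\mathbb P\big((F_i(u))_{i\le k}\in U_1\big)\ge\bS_f\big((F_i(X))_{i\le k}\in U_0\big)-o(1).
\]
\end{enumerate}
\end{lemma}

Property (M3) will be used only through the following product formula.

\begin{lemma}\label{lem:product}
There is $\epsilon_0>0$ with the following property. Let $B=B(y,2a)$ and $A=B(y,3a)\setminus\bar B(y,a)$, and suppose that $f(A)=0$. For $\epsilon\le\epsilon_0$, let $\mathcal E$ be the event that $u_t(A)=0$ and $\|u_t\|_\infty\le\epsilon$ for all $t\le T$. Then, on $[0,T]$, the joint law of $\one_B(u,W)$ and $\one_{B^c}(u,W)$ under $\bP_f(\,\cdot\,;\mathcal E)$ is the product of
\[
\text{the law of }(u,\one_BW)\text{ under }\bP_{\one_Bf}(\,\cdot\,;\mathcal E)
\quad\text{and that of }(u,\one_{B^c}W)\text{ under }\bP_{\one_{B^c}f}(\,\cdot\,;\mathcal E).
\]
\end{lemma}

Finally, let $\bQ_{g,g'}$ be the Yamada--Watanabe coupling. This is the law of $(u,u',W)$ under which $(u,W)\sim\bP_g$, $(u',W)\sim\bP_{g'}$, and $u,u'$ are conditionally independent given $W$. By (M1) and (M2), the conditional law of $u|_{[0,s]}$ given $W$ depends only on $W|_{[0,s]}$. Hence $u|_{[0,s]}$ is conditionally independent of $(u',W)$ given $W|_{[0,s]}$. It follows that (M2) holds for $(u',W)$ in the filtration of the triple, and likewise for $(u,W)$.

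\section{Proof of the abundance of islands}\label{sec:islands}

We call $f\in E$ an \textbf{island at $(x,r)$} if
\[
\operatorname{supp}f\subset\bar B(x,R_0\ell(r)),\qquad r/2\le|f|\le3r,\qquad \|f\|_\infty\le r^\eta.
\]
When working with such an island we measure time and mass in units of $r$, distance in units of $\ell(r)$, and volume in units of $r^\alpha$. This leaves \eqref{eq:hk}--\eqref{eq:loglap} unchanged. The norm $\|\cdot\|_\infty$ and the values of the noise are never rescaled.

Let $K$ be large, and put
\[
\tau=1/K,\qquad \rho=(\log K)^2.
\]
In this section and the next, $c$ and $C$ do not depend on $K$ or $r$. The symbol $o(1)$ refers to $r\downarrow0$ with $K$ fixed.

Let $f$ be an island at $(x,r)$. Let $y\in B(x,1)$ and $1/2\le t<t':=t+4\tau\le1$. Put
\[
B_y=B(y,2\rho\ell(\tau)),\qquad A_y=B(y,3\rho\ell(\tau))\setminus\bar B(y,\rho\ell(\tau)).
\]
Let $\mathcal G_{t,y}$ be the event that
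\begin{itemize}
\item[(G1)] $\one_{B_y}u_t$ is an island at $(y,r/K)$;
\item[(G2)] $u$ does not charge $A_y$ during $[t,t']$;
\item[(G3)] during $[0,t']$, $u$ is carried by $\bar B(x,\rho/2)$ and $\|u\|_\infty\le2r^\eta$;
\item[(G4)] $u_{t'}(B_y^c)\le6$.
\end{itemize}

\begin{prop}\label{prop:count}
There is $\delta>0$ such that, if $K$ is large and $r$ is small depending on $K$, then $\bP_f(\mathcal G_{t,y})\ge K^{\delta-\alpha}$ for all $x,f,t,y$ as above.
\end{prop}

\begin{proof}
\step1 We reduce the claim to an estimate for $X$. Put
\[
F=F_{[t,t'],B(y,3\rho\ell(\tau))},\qquad Y=KX_{t-\tau}\big(B(y,\ell(\tau))\big),\qquad Z=|X_{t'}|.
\]
We shall prove that
\begin{equation}\label{eq:goal}
\bS_f[Y;F=0]\ge K^{2\delta-\alpha}.
\end{equation}
Assume this for now. We have $V^{F+Z}\le V^F+1$ and $|f|\le3$. The Markov property at time $t-\tau$ and \eqref{eq:palm} therefore give $\bS_f[Ye^{-F-Z}]\ge e^{-4}\bS_f[Ye^{-F}]$. Hence
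\[
\bS_f[Y;F=0,\ Z\le5]\ge(e^{-4}-e^{-5})K^{2\delta-\alpha}.
\]
Decompose $X$ after time $t-\tau$ into clusters. Consider the event that some cluster born in $B(y,\ell(\tau))$ is $\tau$-regular, while the sum of the others satisfies $F=0$ and $Z\le5$. Such a regular cluster has $F=\infty$, so there is at most one choice for it. By the Mecke formula and \eqref{eq:regular}, the event has probability at least $c\,\bS_f[Y;F=0,Z\le5]$.

On this event the support and mass conditions in (G1), (G2) and (G4) hold, with room to spare in the mass bounds. By Lemma~\ref{lem:hit}, the support condition in (G3) fails with probability at most $Ce^{-c\rho}$, which is smaller than any power of $\tau$. We transfer these conditions to $u$ by Lemma~\ref{lem:transfer}(2). The supremum bounds in (G1) and (G3) hold with probability $1-o(1)$ by Lemma~\ref{lem:transfer}(1), because
\[
\|P_tf\|_\infty+r^{2\eta}\le Cr^{1-\alpha}+r^{2\eta}\le(r/K)^\eta
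\]
for small $r$. So \eqref{eq:goal} implies the proposition.

\step2 We express \eqref{eq:goal} in terms of a reversed path. Put $v(s,z)=V^F(t-s,z)$ for $0<s\le t$, and let $s_k=2^k\rho^{d_w}\tau$. By \eqref{eq:mass} and Lemma~\ref{lem:hit},
\begin{equation}\label{eq:vup}
v(s,z)\le2/s,\qquad\text{and}\qquad v(s,z)\le Cs^{-1}e^{-2d(z,y)/\ell(s)}\quad\text{for }s\ge s_0.
\end{equation}
Let $\Gamma(s)=\int_0^s(\tau\vee s')^{-\alpha}\dd s'$. Let $\phi$ be the multiple of $\one_{B(y,\ell(\tau))}$ with integral $1/\Gamma(s)$. Then $\int_0^s\sup V_{s'}\phi\,\dd s'\le\int_0^s\sup P_{s'}\phi\,\dd s'\le C$. So \eqref{eq:fk} gives $v(s)\ge V_s\phi\ge cP_s\phi$, and
\begin{equation}\label{eq:vlow}
v(s,z)\ge\frac{c_R}{s^\alpha\Gamma(s)}\qquad\text{if }s\ge s_0,\ d(z,y)\le R\ell(s).
\end{equation}

Let $\Pi_{s,z}$ be the law of the diffusion started at $z$ at time $s$, and put
\[
\psi(s,z)=\Pi_{s,z}\Big[f(\xi_t)e^{-\int_s^tv(s',\xi_{s'})\dd s'}\Big].
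\]
If $f$ has no density, $f(\xi_t)\Pi_{s,z}$ means the mixture of the bridges from $z$ to $w$ with weight $G_{t-s}(z,w)f(\dd w)$. Since $\langle f,v(t)\rangle\le12$, formula \eqref{eq:palm} and the symmetry of $G$ give
\begin{equation}\label{eq:Ypsi}
\bS_f[Y;F=0]\ge e^{-12}K\int_{B(y,\ell(\tau))}\psi(\tau,z)\,m(\dd z).
\end{equation}
On paths $(\xi_s)_{s_0\le s\le t}$ define
\[
\bM=\int m(\dd z)\,v(s_0,z)f(\xi_t)\Pi_{s_0,z},\qquad H=\frac12\int_{s_0}^tv(s,\xi_s)\,\dd s.
\]
By \eqref{eq:fk}, symmetry and \eqref{eq:vlow},
\begin{equation}\label{eq:first}
\bM(e^{-H})=\langle f,v(t)\rangle\ge c/\Gamma(1).
\end{equation}

Let $n$ be the largest integer with $s_n\le1/4$, so that $n\sim\log_2K$. Put $\Delta_k=d(\xi_{s_k},y)/\ell(s_k)$. We have
\[
\Delta_k\le2^{-1/d_w}\Delta_{k-1}+d(\xi_{s_k},\xi_{s_{k-1}})/\ell(s_k).
\]
By \eqref{eq:exit}, the exponential of the last term has bounded conditional expectation. Moreover $\int v(s_0,z)e^{d(z,y)/\ell(s_0)}m(\dd z)\le Cs_0^{\alpha-1}$ by \eqref{eq:vup}, and $P_{t-s_n}f\le C$ in the rescaled units. Summing the recursion and applying Markov's inequality, we obtain
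\begin{equation}\label{eq:ld}
\bM(1)\le Cs_0^{\alpha-1},\qquad
\bM\Big(\sum_{k=0}^j\Delta_k\ge R(j+1)\Big)\le s_0^{\alpha-1}(Ce^{-cR})^{j+1}
\end{equation}
for all $j\le n$ and $R>0$.

\step3 We claim that, for some $\delta\in(0,1/4]$ and all large $K$,
\begin{equation}\label{eq:second}
\bM(e^{-2H})\ge K^{4\delta-\alpha}.
\end{equation}
We have $\Gamma(1)\le CK^{(\alpha-1)^+}\log K$. So \eqref{eq:first}, \eqref{eq:ld} and the Cauchy--Schwarz inequality give
\[
\bM(e^{-2H})\ge\bM(e^{-H})^2/\bM(1)\ge\rho^{-C}K^{-|1-\alpha|}.
\]
This proves \eqref{eq:second} when $\alpha>1/2$.

\step4 Let $\alpha=1/2$. We show that the Cauchy--Schwarz inequality loses a constant factor at a positive fraction of the scales. Fix $R$ such that $Ce^{-cR/4}\le e^{-1}$ for the constants in \eqref{eq:ld}. Call $k<n$ \emph{central} if $\Delta_k,\Delta_{k+1}\le R$.

Let $\mathscr K$ be the $\sigma$-field generated by $\xi_{s_0},\dots,\xi_{s_n}$ and $\xi_t$. Given $\mathscr K$, the path consists of independent bridges. Let $k$ be central, write $s=s_k$, and put $H_k=\frac12\int_s^{2s}v(s',\xi_{s'})\dd s'\in[0,\log2]$. We claim that the variance of $H_k$ under the bridge is at least $c$.

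During the middle half of $[s,2s]$, the density of the bridge on $B(y,\ell(s))$ is at least $cs^{-\alpha}$. There $v\ge c/s$ by \eqref{eq:vlow}. So the mean of $H_k$ is at least a constant $c_1>0$.

Now let $\beta\in(0,1/4)$ and $\Lambda>1$. As $\X$ is connected and $r$ is small, there is a point $z$ with $d(z,y)=\Lambda\ell(s)$. By \eqref{eq:hk}, with probability at least $c(\beta,\Lambda)>0$ the bridge lies in $B(z,\ell(s))$ at both times $(1+\beta)s$ and $(2-\beta)s$. Condition on these two positions. At each intermediate time, the density of the bridge is at most $C$ times that of the free diffusion run from the endpoint that is nearer in time. By \eqref{eq:vup} and \eqref{eq:exit}, the conditional mean of $H_k$ is at most $2\beta+Ce^{-\Lambda}$. Choose $\beta,\Lambda$ so that this is at most $c_1/2$. The variance of $H_k$ is then at least $c(\beta,\Lambda)c_1^2/4$, as claimed.

Since $H_k\in[0,\log2]$, the variance of $e^{-H_k}$ is also bounded below. If $J$ is the number of central indices, independence of the bridges gives
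\[
\bM(e^{-2H}\mid\mathscr K)\ge(1+c_2)^J\,\bM(e^{-H}\mid\mathscr K)^2
\]
for a constant $c_2>0$. If $\sum_{k\le n}\Delta_k<R(n+1)/4$, then fewer than $(n+1)/4$ indices have $\Delta_k>R$, and so $J\ge(n-1)/2$. Hence $\bM((1+c_2)^{-J})\le Cs_0^{-1/2}e^{-cn}$ by \eqref{eq:ld}. By the Cauchy--Schwarz inequality and \eqref{eq:first},
\[
\bM(e^{-2H})\ge\frac{\bM(e^{-H})^2}{\bM((1+c_2)^{-J})}\ge cK^{-1/2}e^{cn}.
\]
This proves \eqref{eq:second} for $\alpha=1/2$.

\step5 It remains to make the path start close to $y$. Let $j=\lfloor\frac{\delta}{2+\alpha}\log_2K\rfloor$. By \eqref{eq:ld}, there is $R'$, independent of $K$, such that $\bM(\Delta_k>R'\text{ for all }k\le j)\le K^{-\alpha}$. By \eqref{eq:second}, some $k\le j$ therefore satisfies
\[
\frac{K^{4\delta-\alpha}}{2(j+1)}\le\bM(e^{-2H};\Delta_k\le R')\le2K\int_{\bar B(y,R'\ell(s_k))}\psi(s_k,z)\,m(\dd z).
\]
The last inequality uses $v(s_0)\le2K$. Since $v\le2/s$, we have $\psi(\tau)\ge(\tau/s_k)^2P_{s_k-\tau}\psi(s_k)$. Thus, by \eqref{eq:hk},
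\[
K\int_{B(y,\ell(\tau))}\psi(\tau,z)\,m(\dd z)\ge c\Big(\frac{\tau}{s_k}\Big)^{2+\alpha}\frac{K^{4\delta-\alpha}}{j+1}\ge\rho^{-C}K^{3\delta-\alpha}.
\]
With \eqref{eq:Ypsi}, this proves \eqref{eq:goal}.
\end{proof}

\section{Proof of the existence of switches}\label{sec:switch}

\subsection{Amplification of a small difference}
We keep the units of Section~\ref{sec:islands}. The next lemma shows that a small excess of mass can decide survival, whatever the role of the noise.

\begin{lemma}\label{lem:amp}
Let $K$ be large and $r$ small depending on $K$. Let $g,g'\in E$ be carried by $\bar B(x,\rho/2)$, with
\[
\|g\|_\infty,\|g'\|_\infty\le2r^\eta,\qquad |g|+\tau/2\le|g'|\le7.
\]
Let $T\in[3,4]$. Then, with $\bQ_{g,g'}$-probability at least $q:=1/(K\rho)$, both $u$ and $u'$ are carried by $\bar B(x,\rho)$ and bounded by $3r^\eta$ on $[0,T]$, and
\[
u_T=0,\qquad 1/2\le|u'_T|\le\rho.
\]
\end{lemma}

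\begin{proof}
By \eqref{eq:mass} and Lemma~\ref{lem:transfer}, for $s\in[1,2]$,
\[
\bQ_{g,g'}(u_s=0,\ u'_s\ne0)\ge e^{-2|g|/s}-e^{-2|g'|/s}-o(1)\ge c/K.
\]
Let $S$ be the first multiple of $K^{-2}$ at which $u$ vanishes, and let $Z=|u'_S|$. Then
\[
\int_1^2\one_{\{u_s=0,\,u'_s\ne0\}}\dd s\le K^{-2}+\one_{\{S\le2\}}\int_0^2\one_{\{u'_{S+s}\ne0\}}\dd s.
\]
Both processes are bounded by $3r^\eta$ with probability $1-o(1)$. So we may use the Markov property of $u'$ in the joint filtration and apply Lemma~\ref{lem:transfer} from time $S$. This gives
\begin{align*}
c/K&\le K^{-2}+\E\Big[\int_0^2(1-e^{-2Z/s})\dd s;\ S\le2\Big]+o(1)\\
&\le2K^{-2}+C\log K\;\E[Z\wedge1;\ S\le2]+o(1).
\end{align*}
Hence $\E[Z\wedge1;S\le2]\ge c/(K\log K)$.

On $\{S\le2\}$ we have $T-S\in[1,4]$. By \eqref{eq:mass}, super-Brownian motion with initial mass $Z$ has mass at least $1$ at time $T-S$ with probability at least $c(Z\wedge1)$. Another application of Lemma~\ref{lem:transfer} yields
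\[
\bQ_{g,g'}(u_T=0,\ |u'_T|\ge1/2)\ge c/(K\log K).
\]
By \eqref{eq:mass} and Lemmas~\ref{lem:hit} and~\ref{lem:transfer}, the remaining conditions fail with probability at most $Ce^{-c\rho}+o(1)$.
\end{proof}

\subsection{The induction on scales}
Fix finitely many test functions $e_k\in L^2(m\otimes\pi)$ and a number $\varepsilon>0$. Let $f$ be an island at $(x,r)$. In the units of this island, put $B=B(x,2\rho)$ and $\omega=(u,\one_BW)|_{[0,4]}$. A \textbf{switch of cost $\chi$} for $f$ is a probability law of pairs $(\omega,\omega')$ such that
\begin{itemize}
\item[(S1)] each marginal has a density with respect to the $\bP_f$-law of $\omega$, and this density has second moment at most $\chi$;
\end{itemize}
and such that, almost surely,
\begin{itemize}
\item[(S2)] $|W_t(\one_Be_k)-W'_t(\one_Be_k)|\le\varepsilon$ for all $k$ and all $t\le4$;
\item[(S3)] $u$ and $u'$ are carried by $\bar B(x,\rho)$ and bounded by $3r^\eta$;
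\item[(S4)] $u_4=0$ and $1/2\le|u'_4|\le\rho$.
\end{itemize}

\begin{prop}\label{prop:switch}
There are $r_0>0$ and $\chi<\infty$, not depending on $(e_k)$ or $\varepsilon$, such that every island at $(x,r)$ with $r\le r_0$ has a switch of cost $\chi$.
\end{prop}

\begin{proof}
\step1 We fix the constants. Let $\mathcal I$ be the set of pairs $i=(t,y)$ such that $t\in\{1/2,1/2+4\tau,\dots\}$, $t+4\tau\le1$, and $y$ lies in a fixed maximal $6\rho\ell(\tau)$-separated subset of $B(x,1)$. By \eqref{eq:hk},
\[
\#\mathcal I\asymp K^{1+\alpha}\rho^{-d_h}.
\]
Take $K$ so large that Proposition~\ref{prop:count} and Lemma~\ref{lem:amp} apply, $3K^{-\eta}\le2$, and
\begin{equation}\label{eq:choice}
qK^{\delta-\alpha}\,\#\mathcal I\ge2,\qquad (\#\mathcal I)^2\le\chi:=K^{3+2\alpha}.
\end{equation}
Then take $r_0$ small enough for those two results, with $3r_0^\eta\le\epsilon_0$.

We show that switches of cost $\chi$ exist at all sufficiently small scales, and that their existence at scale $r/K$ implies their existence at scale $r\le r_0$. Both constructions are Borel in $f$ for fixed $(x,r)$, so the densities can be chosen jointly measurable.

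\step2 Let $r$ be small, depending also on $(e_k)$ and $\varepsilon$. By Doob's inequality, $|W_t(\one_Be_k)|\le\varepsilon/2$ for all $k$ and $t\le4$ with probability $1-o(1)$, uniformly in $B$. Intersect this event with the event in (S3) for $u$, and then with either $\{u_4=0\}$ or $\{1/2\le|u_4|\le\rho\}$. By \eqref{eq:mass} and Lemmas~\ref{lem:hit} and~\ref{lem:transfer}, both intersections have probability at least $c$. The product of the two conditional laws is a switch of cost $1/c$, and we may assume that $1/c\le\chi$.

\step3 Let $r\le r_0$, and suppose that all islands at scale $r/K$ have switches of cost $\chi$. For $i=(t,y)\in\mathcal I$ we define a subprobability measure $\nu_i$ on pairs of paths $(u,W),(u',W')$.
\begin{itemize}
\item On $[0,t]$ the two paths coincide and follow $\bP_f$, restricted to the conditions of $\mathcal G_i$ that concern times up to $t$.
\item On $[t,t']$, inside $B_y$, they follow the switch of the island $\one_{B_y}u_t$.
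\item On $[t,t']$, outside $B_y$, they coincide and independently follow $\bP_{\one_{B_y^c}u_t}$, restricted to (G2)--(G4).
\item The states $g,g'$ at time $t'$ then satisfy the hypotheses of Lemma~\ref{lem:amp}. On $[t',4]$ the paths follow $\bQ_{g,g'}$, restricted to the event of that lemma and multiplied by a factor at most one that makes its mass exactly $q$.
\end{itemize}
Conditions (S2)--(S4) hold $\nu_i$-almost everywhere, since the two noises differ only in $[t,t']\times B_y$.

Let $p_i$ be the mass of the measure constructed up to time $t'$, so that $\nu_i$ has mass $qp_i$. We apply (M2) and Lemma~\ref{lem:product} at time $t$, with $a=\rho\ell(\tau)$ and $\epsilon=2r^\eta$. They show that $\bP_f(\,\cdot\,;\mathcal G_i)$ arises from the same recipe, with the switch replaced by the subprobability measure $\bP_{\one_{B_y}u_t}(\,\cdot\,;\mathcal E)$. The marginals of the switch are carried by $\mathcal E$, by (S3) and $3K^{-\eta}\le2$.

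Consequently $p_i\ge\bP_f(\mathcal G_i)$. Moreover, either marginal of the measure constructed up to time $t'$ has $\bP_f$-density
\[
D_i=\one_{\mathcal G_i}L_i,
\]
where $L_i$ is the density of the corresponding marginal of the switch, evaluated at $\one_{B_y}(u,W)$ on $[t,t']$. The same lemma gives
\begin{equation}\label{eq:D}
\E[D_i\mid\mathscr F_t]\le1,\qquad \E D_i^2\le\chi p_i,\qquad \E[D_iD_j]\le1\quad(i\ne j).
\end{equation}
For the last bound, suppose first that $i$ and $j$ have different times. We then condition at the later time and use the first bound twice. If the times are equal, the two balls of radius $3\rho\ell(\tau)$ are disjoint. We then apply Lemma~\ref{lem:product} to the first ball to integrate out $L_i$, and to the second to integrate out $L_j$.

Given its own past up to $t'$, either marginal of $\nu_i$ continues according to a mixture of measures of mass $q$, each dominated by the law in (M2). So its density on $[0,4]$ is $D_ih_i$, where
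\[
0\le h_i\le1,\qquad \E[h_i\mid\mathscr F_{t'}]=q\quad\text{on }\{D_i>0\}.
\]

Put $N=\sum_ip_i$. By Proposition~\ref{prop:count} and \eqref{eq:choice}, $qN\ge2$. Let $\nu=(qN)^{-1}\sum_i\nu_i$, which is a probability measure. By \eqref{eq:D} and $h_i^2\le h_i$, the density of either marginal of $\nu$ has second moment
\[
\frac{\E\big(\sum_iD_ih_i\big)^2}{(qN)^2}\le\frac{q\chi N+(\#\mathcal I)^2}{(qN)^2}\le\frac\chi2+\frac\chi4\le\chi.
\]
Discarding the noise outside $B$ replaces each density by a conditional expectation, which does not increase its second moment. We have obtained a switch of cost $\chi$ for $f$.
\end{proof}

\section{Proof of the main results}\label{sec:main}

We return to the original units. We first show that the process passes through an island before it dies.

\begin{lemma}\label{lem:top}
Let $f\ne0$ and $\bP_f(\zeta<T)>0$. Then there are $r\le r_0$, $x\in\X$ and $s<T-4r$ such that $u_s$ is an island at $(x,r)$ with positive probability.
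\end{lemma}

\begin{proof}
Start $X$ from $g$. Consider the event that exactly one cluster survives until time $r$, and that it is $r$-regular and born in $B(x,\ell(r))$. By \eqref{eq:mass} and \eqref{eq:regular}, its probability is at least
\begin{equation}\label{eq:onecluster}
c\,r^{-1}g\big(B(x,\ell(r))\big)e^{-2|g|/r}.
\end{equation}
In case (II) we take $g=f$, $x\in\operatorname{supp}f$, and $s=r$ small.

Consider case (I), and let $r$ be small. By continuity at $\zeta$, there is a rational time before $T-6r$ at which $r<|u|<2r$ and $\|u\|_\infty<1$ with positive probability. Restart from such a state. The bound $|b|+\sigma^2\le Cu$ gives $\E|u_t|\ge r/2$ and $\E|u_t|^4\le Cr^4$ for $t\le r$. By Lemma~\ref{lem:transfer}(1), $\|u_t\|_\infty\le r^\eta$ on $[r/2,r]$ with probability $1-o(1)$. Hence $\E\int\sigma(u_t)^2\dd m\ge cr$ on that interval. It\^o's formula for $\|P_{2r-t}u_t\|_{L^2(m)}^2$ now gives
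\[
\E\|P_ru_r\|^2_{L^2(m)}\ge c\int_{r/2}^r\E\int G_{4r-2t}(y,y)\sigma(u_t(y))^2m(\dd y)\,\dd t\ge cr^{2-\alpha}.
\]

Let $\mu$ be the maximum of $u_r(B(x,\ell(r)))$ over $x$ in a fixed maximal $\ell(r)$-separated set. By \eqref{eq:hk}, $\|P_ru_r\|^2_{L^2(m)}\le Cr^{-\alpha}\mu|u_r|$. Thus $\E[\mu|u_r|]\ge cr^2$, while $\mu\le|u_r|$. By the Paley--Zygmund and Markov inequalities, with positive probability
\[
\mu\ge cr,\qquad |u_r|\le Cr,\qquad \|u_r\|_\infty\le r^\eta.
\]
From such a state, \eqref{eq:onecluster} and Lemma~\ref{lem:transfer} give an island after a further time $r$, with probability at least $c-o(1)$. There are finitely many possible centres, so one of them works.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
In part (2), choose $T$ with $\bP_f(\zeta<T)>0$. Take $r,x,s$ from Lemma~\ref{lem:top}, and let $p>0$ be the probability of the island. Given $(e_k)$ and $\varepsilon$, define a law $\nu$ of pairs $(u,W),(u',W')$ as follows.
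\begin{itemize}
\item Up to time $s$ they coincide and follow $\bP_f$, conditioned on the island.
\item On $[s,s+4r]$ they follow the switch of Proposition~\ref{prop:switch}, with a common independent noise outside its ball.
\item Afterwards they follow the coupling $\bQ$.
\end{itemize}
By (M2) and Lemma~\ref{lem:product}, both marginals have $\bP_f$-densities with second moment at most $\chi/p$. Also $|W_t(e_k)-W'_t(e_k)|\le\varepsilon$ for all $t$ and $k$.

Let $\mathcal A=\{\zeta>s+4r\}$ in part (1) and $\mathcal A=\{\zeta=\infty\}$ in part (2). By (S4), there is $c_*>0$, not depending on $(e_k)$ or $\varepsilon$, such that
\[
\nu(u\notin\mathcal A,\ u'\in\mathcal A)\ge c_*.
\]
Suppose that $\one_{\mathcal A}$ is almost surely a function of $W$. Then there is a bounded Lipschitz function $\Phi$ of finitely many variables $W_{t_k}(e_k)$ with
\[
\|\one_{\mathcal A}-\Phi\|_{L^2(\bP_f)}\le\tfrac14c_*\sqrt{p/\chi}.
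\]
Construct $\nu$ with these $e_k$. The Cauchy--Schwarz inequality, applied to each marginal, gives
\[
c_*\le\tfrac12c_*+\int|\Phi(W)-\Phi(W')|\,\dd\nu\le\tfrac12c_*+C_\Phi\varepsilon.
\]
This is false for small $\varepsilon$, which proves (1) and (2).

By \eqref{eq:mass} and Lemma~\ref{lem:transfer}, all sufficiently small $f\ne0$ die out with positive probability. So no local construction exists.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spde}]
\step1 Solutions exist for every $f\in E$, by the usual approximation \cite{Shi}. Replace $b,\sigma$ by Lipschitz approximations that vanish at the endpoints of $I$. By \cite[Theorems 1.3 and 1.4 and Proposition 1.5]{FSY}, the approximating equations have solutions, and comparison with constants keeps them in $I$. The H\"older bound in the proof of Lemma~\ref{lem:transfer} gives tightness, and every limit point is a solution.

\step2 Assume uniqueness in law. We check that the joint law of $(u,W)$ is unique, following Cherny \cite{Che}. Let $\bar W$ be an independent white noise, and put
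\[
W^\perp=\one_{\{\sigma(u)=0\}}W+\one_{\{\sigma(u)\ne0\}}\bar W.
\]
This is a white noise. For deterministic square integrable $h$, the change of measure with density $\exp(W^\perp(h)-\|h\|_2^2/2)$ adds a drift to $W$ only where $\sigma(u)=0$. So it does not change the law of $u$. These densities span a dense subspace of the square integrable functions of $W^\perp$, and hence $u$ is independent of $W^\perp$. The martingale measure $\sigma(u)W$ is determined by $u$. Thus $W$ is recovered from $(u,W^\perp)$, and the joint law $\bP_f$ is unique.

Borel dependence on $f$ and (M2) are standard consequences of well-posedness \cite[Theorems 4.4.2 and 4.4.6]{EK}. For (M3), take independent solutions $(u^i,W^i)$. Until time $S$ we have $u^1u^2=0$. Since $b(0)=\sigma(0)=0$, the sum $u^1+u^2$ solves \eqref{eq:spde} up to $S$ with the white noise $\one_BW^1+\one_{B^c}W^2$. Continue after $S$ with the law $\bP_{u^1_S+u^2_S}$. The result is a solution, so its law is $\bP_{f_1+f_2}$.

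Thus $(\bP_f)$ is a local noise model, and Theorem~\ref{thm:local}(1) gives the second assertion.

\step3 Suppose that pathwise uniqueness held for every $f$. The Yamada--Watanabe theorem \cite{Kur} would give uniqueness in law and a strong solution for every $f$. By Step 2 this would be a local construction, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fkpp}]
We first verify uniqueness in law. Since $b/\sigma$ is bounded and $m(\X)<\infty$, Girsanov's theorem reduces this to $\theta=0$. For two solutions, let $\Upsilon_n(t)$ be the supremum over $x_1,\dots,x_n$ of the absolute difference between their moments $\E\prod_{i\le n}u_t(x_i)$. It\^o's formula for $\prod_iP_{t-s}u_s(x_i)$ gives, on bounded time intervals,
\[
\Upsilon_n(t)\le C_n\int_0^t(t-s)^{-\alpha}\big(\Upsilon_n(s)+\Upsilon_{n-1}(s)\big)\dd s.
\]
By induction and Gronwall's lemma, all $\Upsilon_n$ vanish. So the one-time laws are unique, and hence so is the law of the process \cite[Theorem 4.4.2]{EK}.

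Next we show that the solution is absorbed in finite time. Put $h(a)=\int_0^ae^{-2\theta z/\kappa}\dd z$. Then $h(|u_t|)$ is a bounded martingale, and therefore
\[
\E\int_0^\infty\langle u_t,1-u_t\rangle\,\dd t<\infty.
\]
The laws of $u_t$, $t\ge1$, are tight in $C(\X)$, by the continuity of $G_1$ and the H\"older bound in the proof of Lemma~\ref{lem:transfer}. Along some sequence of times they thus converge to a law on continuous $\{0,1\}$-valued functions. These functions are constant because $\X$ is connected. By \eqref{eq:mass} and Lemma~\ref{lem:transfer}, $\bP_g(\zeta\le1)\to1$ as $\|g\|_\infty\to0$. The same applies to $1-u$, which solves \eqref{eq:fkpp} with $-\theta$ and $-W$.

So $u$ reaches $0$ or $1$ in finite time, and $\bP_g(\zeta=\infty)=h(|g|)/h(m(\X))$. Theorem~\ref{thm:local}(2) applies. It shows that $p=\bP_f(\zeta=\infty\mid W)$ is not almost surely in $\{0,1\}$, so there is no strong solution. Under $\bQ_{f,f}$, the processes $u,u'$ are solutions with the same noise in a common filtration. The event in the corollary has probability $\E[p(1-p)]>0$.
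\end{proof}

\appendix
\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:hit}}
By monotone convergence it suffices to bound $V=V^F$ for $F=\sum_k\langle X_{t_k},\phi_k\rangle$, where $t_k\le T$ and $\phi_k=0$ off $O$. Here $V(s,\cdot)$ refers to the terms with $t_k>s$. It is bounded, and it vanishes for $s\ge T$. Until $\xi$ meets the closure of $O$, the process
\[
V(s+t,\xi_t)-\frac12\int_0^tV(s+t',\xi_{t'})^2\dd t'
\]
is a martingale.

Fix $h>0$ and let $w(t)=2/(h-t)$, so that $w'=w^2/2$. The drift of $U_t=V(s+t,\xi_t)-w(t)$ is $\frac12(V+w)U_t$. So $U^+$ is a bounded submartingale, and it vanishes near time $h$. For $a<d(z,O)$, optional stopping gives
\[
V(s,z)\le\frac2h+\Pi_z(T_a\le h)\sup_{\R_+\times\bar B(z,a)}V.
\]
Let $\varrho(z)=d(z,O)\wedge D$ with $D<\infty$, and put $M=\sup\varrho^{d_w}V<\infty$. Take $a=\varrho(z)/2$ and $h=\epsilon\varrho(z)^{d_w}$. By \eqref{eq:exit}, a small constant $\epsilon$ gives $M\le2/\epsilon+M/2$. Letting $D\to\infty$, we get $V(s,z)\le Cd(z,O)^{-d_w}$.

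Finally, let $a=d(z,O)$ and stop the submartingale $V(t,\xi_t)$ at $T_{a/2}\wedge T$. This gives $V(0,z)\le Ca^{-d_w}\Pi_z(T_{a/2}\le T)$, and \eqref{eq:exit} completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:transfer}}
By linear growth, all moments of $u_t(x)$ are bounded uniformly in $t\le1$, $x\in\X$ and $\|f\|_\infty\le1$. Combine the moment and increment estimates of \cite[Lemmas 2.2 and 2.4]{FSY} with the Kolmogorov--Chentsov theorem of \cite{KU}. For some $\eta>0$, they show that the $3\eta$-H\"older norm of $u_t(x)-P_tf(x)$ on $[0,1]\times\X$ has uniformly bounded expectation. This field vanishes at $t=0$, and (1) follows.

For (2), let $F=\sum_k\langle u_{t_k},\phi_k\rangle$ with $t_k\le4r$, and let $V$ be as in the preceding proof. Put
\[
\Xi_s=\sum_{t_k\le s}\langle u_{t_k},\phi_k\rangle+\langle u_s,V(s)\rangle.
\]
By the mild equations for $u$ and $V$ and the stochastic Fubini theorem, $\Xi$ is a continuous semimartingale. Its drift is $\langle b(u),V\rangle+\frac12\langle u,V^2\rangle$, and its quadratic variation has rate $\langle\sigma(u)^2,V^2\rangle$. Moreover $|\langle b(u),V\rangle|\le C\Xi$.

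Choose $\epsilon_0\le1$ so that
\[
\gamma(\epsilon)=\sup_{0<u\le2\epsilon}\max\{\sigma(u)^2/u,\ u/\sigma(u)^2\}
\]
is finite for $\epsilon\le\epsilon_0$, and put $\lambda_s=\gamma(\epsilon)e^{C(4r-s)}$. By It\^o's formula, $e^{-\lambda_s\Xi_s}$ is a submartingale and $e^{-\Xi_s/\lambda_s}$ is a supermartingale until $\|u\|_\infty$ reaches $2\epsilon$. If $\|f\|_\infty\le\epsilon$ and $r^{2\eta}<\epsilon$, part (1) gives
\begin{equation}\label{eq:sandwich}
e^{-\lambda_0\langle f,V^F(0)\rangle}-o(1)\le\E e^{-F(u)}\le e^{-\langle f,V^F(0)\rangle/\lambda_0}+o(1).
\end{equation}
The error does not depend on $F$, so \eqref{eq:sandwich} extends to all linear $F$.

With $\epsilon=3r^\eta$ we have $\lambda_0\to1$, and hence $\E e^{-F(u)}-\bS_fe^{-F(X)}\to0$ uniformly. Sums of linear functionals are linear, so the same holds for every polynomial in $e^{-F_1},\dots,e^{-F_k}$. By the Stone--Weierstrass theorem it holds for every continuous function of $(F_1,\dots,F_k)$ on $[0,\infty]^k$. Choosing such a function between $\one_{U_0}$ and $\one_{U_1}$ proves (2). \qed

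\subsection{Proof of Lemma~\ref{lem:product}}
Suppose that the process starts from a state bounded by $\epsilon_0$ whose support is at positive distance from an open set $O$. Then almost surely it stays off $O$ for a positive time. Indeed, Lemma~\ref{lem:hit} shows that the probability of staying off $O$ until time $4r$ tends to one as $r\downarrow0$; in case (I) we also use \eqref{eq:sandwich}.

Take the coupling of (M3) with $f_1=\one_Bf$ and $f_2=\one_{B^c}f$. Suppose that $S<\infty$, and that $u^1_S$ and $u^2_S$ vanish on $A$ and are bounded by $\epsilon_0$. By path continuity, $u^1_S$ is then carried by $\bar B(y,a)$ and $u^2_S$ by $B(y,3a)^c$. Given $\mathscr F_{S+}$, each $u^i_{S+\cdot}$ is again a process as in (I) or (II). By the first paragraph, $u^1$ stays in $\bar B(y,3a/2)$ and $u^2$ stays off $B$ for a positive time after $S$. This contradicts the definition of $S$, so the supposed event is null.

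It follows that $S>T$ almost surely on $\{u\in\mathcal E\}$, and also on $\{u^1\in\mathcal E,\ u^2\in\mathcal E\}$. These two events therefore agree almost surely. On them,
\[
\one_B(u,W)=(u^1,\one_BW^1),\qquad \one_{B^c}(u,W)=(u^2,\one_{B^c}W^2)
\]
throughout $[0,T]$. The two pairs on the right are independent, which proves the lemma. \qed

\end{document}
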